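# Monodromy actions on Bethe vectors for all untwisted quantum affine algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a formula for the action of the monodromy matrix on off-shell Bethe vectors, valid for every untwisted quantum affine algebra and every finite-dimensional auxiliary module. It covers arbitrary products of arbitrary monodromy entries. We deduce the algebraic Bethe ansatz in all types: on-shell Bethe vectors, when nonzero, are eigenvectors of all the transfer matrices. We also prove that the universal weight function is rational on every finite-dimensional module.

## 1. Introduction

Belliard, Pakuliak, Ragoucy and Slavnov [BPRS] computed the action of $T_{ij}(w_1)\cdots T_{ij}(w_n)$ on the off-shell Bethe vectors of $U_q(\widehat{\mathfrak{gl}}_3)$. The strongest related results known to me are the following.

* **Action formulas.** These are known for rational $\mathfrak{gl}(m|n)$ models [HLPRS], for $U_q(\widehat{\mathfrak{gl}}_N)$ [LP], and, since 2026, for the Yangians of the classical series [LPR1, LPR2]. In these works the algebra is classical and the auxiliary space is the vector representation.
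* **Eigenvectors.** Eigenvector theorems are known in type $A$ [FKPR, MTV] and for the vector transfer matrix of orthogonal and symplectic models [GR, LPR1]. Aganagic and Okounkov [AO] treat algebras attached to quivers, including types $ADE$, on tensor products of fundamental modules.
* **Arbitrary type.** Eigenvalues and Bethe equations were obtained in [FH, FJMM1] by methods that do not construct eigenvectors. Off-shell Bethe vectors were defined by Enriquez, Khoroshkin and Pakuliak [EKP]. Their rationality on finite-dimensional modules was derived there from a conjecture.

This paper proves three results for every simple Lie algebra $\mathfrak g$ and every $q$ that is not a root of unity.

1. **An action formula for every finite-dimensional auxiliary module** (Theorem B). This extends [BPRS, LP] to types $B,C,D,E,F,G$, to all higher monodromy matrices, and to products of different entries.
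2. **The eigenvector property** for all these transfer matrices, on any finite-dimensional module with a highest $\ell$-weight vector (Theorem C).
3. **Unconditional rationality** of the weight function of [EKP], with explicit denominators (Theorem A(ii)).

Derivatives of Bethe vectors can occur in the general action formula. They do not occur for the vector representation in type $A$, which is worked out in Section 7. Yangians, superalgebras, and the nonvanishing or completeness of Bethe vectors are not treated.

The proof uses the fact that a Gauss factor of the universal $R$-matrix twists the standard coproduct into Drinfeld's, and encodes the projection defining the Bethe vectors [KT2, EKP]. Lemma 1 and Theorem A(i) express these known facts; I prove them in the present conventions. Shuffle algebras were used for the Bethe ansatz of toroidal $\mathfrak{gl}_1$ in [FJMM2].

## 2. Definitions and results

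### 2.1. Quoted facts

Let $\alpha_i$ be the simple roots of $\mathfrak g$ and $b_{ij}=(\alpha_i,\alpha_j)$, with short roots of square length $2$. Fix $q=e^\hbar$, not a root of unity, and put $\kappa_i=q^{b_{ii}/2}-q^{-b_{ii}/2}$.

Let $U$ be $U_q(\widehat{\mathfrak g})$ at level zero. It has Drinfeld generators $e_{i,m},f_{i,m},k_i^{\pm1}$ and $H_{i,r}=\kappa_ih_{i,r}$, with $m\in\mathbb Z$ and $r\ne0$. Set
$$e_i(t)=\sum_m e_{i,m}t^{-m},\qquad f_i(t)=\sum_m f_{i,m}t^{-m},\qquad F_i(t)=\sum_rF_{i,r}t^r=-\kappa_if_i(t),$$
$$\varphi_i^\pm(t)=\sum_{r\ge0}\varphi^\pm_{i,\pm r}t^{\mp r}=k_i^{\pm1}\exp\Big(\pm\sum_{r>0}H_{i,\pm r}t^{\mp r}\Big).$$
With $C_{ij}(r)=(q^{rb_{ij}}-q^{-rb_{ij}})/r$, the relations include
$$\begin{gathered}[H_{i,r},e_{j,m}]=C_{ij}(r)e_{j,m+r},\qquad [H_{i,r},f_{j,m}]=-C_{ij}(r)f_{j,m+r},\\ [F_i(s),e_{j,m}]=\delta_{ij}\,s^m\big(\varphi_i^+(s)-\varphi_i^-(s)\big).\end{gathered}\tag{1}$$
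The matrices $C(r)$ are invertible.

The algebra $U$ is graded by *weight* in the root lattice and by *degree*, the mode index. We write $\beta>0$ if $\beta$ is a nonzero sum of simple roots. All modules are graded by weight, and $k_i$ acts on weight $\mu$ by $q^{(\alpha_i,\mu)}$.

Let $U^+$ and $U^-$ be generated by the $e_{i,m}$ and the $f_{i,m}$ respectively. Let $U^+_{\ge0}$ and $U^-_{\le0}$ be generated by the $e_{i,m}$ and the $f_{i,-m}$ with $m\geq 0$. Let $U_q(\mathfrak b^\pm)$ be the standard Borel subalgebras.

We use the following standard facts [Be, Da, KT1]; see also [FH] and [FJMM1, §2].

**(F1)** There are triangular decompositions $U=U^\pm\otimes U^0\otimes U^\mp$, where $U^0=\mathbb C[k_i^{\pm1},H_{i,r}]$. There is an automorphism exchanging $e_{i,m}$ and $-f_{i,-m}$, and one sending every $e_{i,m}$ to $e_{i,m+1}$.

**(F2)** The standard coproduct satisfies
$$\Delta e_{i,0}=e_{i,0}\otimes1+k_i\otimes e_{i,0},\qquad \Delta f_{i,0}=f_{i,0}\otimes k_i^{-1}+1\otimes f_{i,0},$$
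$$\Delta H_{i,r}\in H_{i,r}\otimes1+1\otimes H_{i,r}+\sum_{\beta>0}U_{-\beta}\otimes U_\beta .$$

**(F3)** The universal $R$-matrix satisfies $\mathcal R\Delta=\Delta^{\rm op}\mathcal R$ and $(\Delta\otimes1)\mathcal R=\mathcal R_{13}\mathcal R_{23}$. It factorizes in $U_q(\mathfrak b^+)\hat\otimes U_q(\mathfrak b^-)$ as $\mathcal R=\mathcal R^+\mathcal K\mathcal R^-$, where
$$\mathcal R^+\in U^+_{\ge0}\hat\otimes U^-_{\le0},\qquad \mathcal R^\pm\in1+\sum_{\beta>0}U_{\pm\beta}\hat\otimes U_{\mp\beta},$$
$$\mathcal K=\exp\Big(-\sum_{r>0}\sum_{i,j}(C(r)^{-1})_{ij}H_{i,r}\otimes H_{j,-r}\Big)q^{-t_\infty}.$$
Here $q^{-t_\infty}$ acts on weights $(\mu,\nu)$ by $q^{-(\mu,\nu)}$. It is usually written last; we have moved it past $\mathcal R^-$.

An element of weight $\beta$ and degree $d$ has affine degree $\beta+d\delta$. Apart from $q^{-t_\infty}$, each factor of $\mathcal R$ is a sum of finite tensors of affine bidegree $(\gamma,-\gamma)$, with $\gamma$ in the positive affine root cone. Identities are read one affine degree at a time.

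A *coloured set* $\bar t$ is a finite set of variables, each with a colour $i$. Its weight is the sum of the corresponding $\alpha_i$. For $s,t$ of colours $i,j$, put
$$\zeta(s,t)=\frac{q^{b_{ij}/2}s-q^{-b_{ij}/2}t}{s-t}.$$
We write $\zeta(\bar s,\bar t)$ for the product over all pairs. For one-variable functions indexed by colours, such as $\psi_i$, we write $\psi(\bar t)=\prod_{t\in\bar t}\psi_{\mathrm{colour}(t)}(t)$. Let $D(\bar t)=\prod(s-t)$, taken over pairs in $\bar t$ of colours $i<j$ with $b_{ij}\neq0$.

A *family* $G$ assigns to each coloured set a function $G(\bar t)$, symmetric in variables of equal colour. Families with values in an algebra have the associative shuffle product
$$(G*G')(\bar t)=\sum_{\bar t=\bar t_1\sqcup\bar t_2}\zeta(\bar t_1,\bar t_2)\,G(\bar t_1)G'(\bar t_2),$$
with unit $\mathbf 1(\bar t)=\delta_{\bar t,\varnothing}$.

**(F4)** [En, NT] The assignment $e_{i,m}\mapsto t^m$, with $t$ of colour $i$, extends to a homomorphism $\sigma$ from $U^+$ to the algebra of scalar families.

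We abbreviate $\sigma(E)(\bar t)$ to $E(\bar t)$. For $E=e_{i_1,m_1}\cdots e_{i_n,m_n}$,
$$E(\bar t)=\sum\ \prod_at_a^{m_a}\prod_{a<b}\zeta(t_a,t_b),\tag{2}$$
summed over enumerations $t_1,\dots,t_n$ of $\bar t$ in which $t_a$ has colour $i_a$. This function is homogeneous of degree $\deg E$. Poles between variables of equal colour cancel by symmetry. Hence $D(\bar t)E(\bar t)$ is a Laurent polynomial, and a polynomial if $E\in U^+_{\ge0}$.

### 2.2. Bethe vectors

Let $W$ be a $U_q(\mathfrak b^-)$-module with a *vacuum* $|0\rangle$. This is a weight vector that is killed by all elements of $U_q(\mathfrak b^-)$ of weight $\beta>0$ and satisfies
$$\varphi_i^-(t)|0\rangle=\psi_i(t)|0\rangle,\qquad\psi_i(t)\in\mathbb C[[t]].$$
We say we are in the *finite-dimensional case* if, in addition, $W$ is a finite-dimensional $U$-module and all $e_{i,m}$ kill $|0\rangle$. Any tensor product of simple finite-dimensional modules is an example.

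Define the *weight function* and the *off-shell Bethe vector* by
$$\mathcal P=(\sigma\otimes1)(\mathcal R^+),\qquad B(\bar t)=\mathcal P(\bar t)|0\rangle .$$
Then $D(\bar t)\mathcal P(\bar t)$ and $\widehat B(\bar t):=D(\bar t)B(\bar t)$ are power series in $\bar t$.

In [EKP, BPRS], Bethe vectors are defined by a projection of a product of currents. In our mode convention this is the map $P:U^-\to U^-_{\le0}$ given by $P(y_1y_2)=\varepsilon(y_1)y_2$, where $\varepsilon$ is the counit. It uses a factorization $U^-=U^-_>\cdot U^-_{\le0}$ in which $U^-_>$ is spanned by $1$ and elements of positive degree.

**Theorem A.**

(i) *With the right side expanded in $|t_1|\ll\dots\ll|t_n|$,*
$$P\big(F_{i_1}(t_1)\cdots F_{i_n}(t_n)\big)=\mathcal P(\bar t)\Big/\prod_{a<b}\zeta(t_a,t_b).$$

(ii) *Let $w$ be a vector in a finite-dimensional $U$-module. There are polynomials $p_i$ with $p_i(0)\neq0$ and $p_i(t)f_i(t)w=0$. For any such polynomials, $D(\bar t)\,p(\bar t)\,\mathcal P(\bar t)w$ is a polynomial in $\bar t$.*

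So $B(\bar t)$ is the usual Bethe vector, in a symmetric normalization. In the finite-dimensional case we fix such $p_i$ for $w=|0\rangle$.

### 2.3. The action formula

Let $(V,\pi_V)$ be a finite-dimensional $U$-module. Define $V(z)$ by $\pi_{V(z)}(x)=z^{\deg x}\pi_V(x)$. The monodromy matrix is
$$T_V(z)=(\pi_{V(z)}\otimes\pi_W)(\mathcal R).$$
Define $\Lambda_V(z)\in\operatorname{End}V[[z]]$ by $\mathcal K(v\otimes|0\rangle)=\Lambda_V(z)v\otimes|0\rangle$ in $V(z)\otimes W$. This is the matrix of vacuum eigenvalues. Write $\varphi_V(\bar t)=\pi_V(\varphi^-(\bar t))$.

The next proposition determines the new Bethe parameters that $T_V(z)$ creates.

**Proposition 1.** *There are finitely many coloured tuples $\bar a$ of nonzero complex numbers, and constant-coefficient differential operators $\mathsf L_{\bar a}$ with coefficients in $\operatorname{End}V$ of weight $\operatorname{wt}\bar a$, such that the functional*
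$$\langle G(\bar x)\rangle_V:=\sum_{\bar a}\mathsf L_{\bar a}\big(D(\bar x)G(\bar x)\big)\Big|_{\bar x=\bar a}$$
*satisfies $\langle E(\bar x)\rangle_V=\pi_V(E)$ for all $E\in U^+$.*

*The tuples can be chosen so that $\zeta(s,\bar a)/\zeta(\bar a,s)$, as $s$ runs over all colours, is a ratio of two $\ell$-weights of $V$ (joint eigenvalues of the $\varphi_i^-(s)$).*

The empty tuple contributes $G(\varnothing)\,\mathrm{Id}_V$. Fix any such functional and set
$$X(\bar t)=\pi_V\big(\mathcal P(\bar t/z)\big),\qquad Y=\sum_{k\ge0}(\mathbf 1-X)^{*k},$$
$$N(\bar t)=\Big\langle\frac{B(\bar t,z\bar x)}{\zeta(z\bar x,\bar t)}\Big\rangle_V\ \varphi_V(\bar t/z)\,\Lambda_V(z).\tag{3}$$
The sum defining $Y(\bar t)$ is finite, and $X*Y=Y*X=\mathbf 1$. By Theorem A(ii), $X$ and $Y$ are rational matrix functions. They do not depend on $W$, and they lower weights by $\operatorname{wt}\bar t$.

Both $N(\bar t)$ and $T_V(z)B(\bar t)=\big(T_{kl}(z)B(\bar t)\big)_{k,l}$ are matrices with entries in $W$.

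**Theorem B (action formula).** *For every $\mathfrak g$, $V$, $W$ and $\bar t$,*
$$\boxed{\,T_V(z)B(\bar t)=\sum_{\bar t=\bar t_1\sqcup\bar t_2\sqcup\bar t_3}\zeta(\bar t_1,\bar t_2)\zeta(\bar t_1,\bar t_3)\zeta(\bar t_2,\bar t_3)\,\psi(\bar t_3)\;X(\bar t_1)N(\bar t_2)Y(\bar t_3).\,}\tag{4}$$
*After clearing the differences $s-t$ with $s,t\in\bar t$ from the denominators, this is an identity of power series in $\bar t$ whose coefficients are Laurent series in $z$. In the finite-dimensional case it is an identity of rational functions of $\bar t$ over $\mathbb C((z))$.*

Thus each monodromy entry sends $B(\bar t)$ to a finite linear combination of Bethe vectors $\widehat B(\bar t_2,z\bar a)$ and their derivatives in the added parameters.

For multiple actions, take $V=V_1(c_1)\otimes\dots\otimes V_n(c_n)$ with any $c_k\in\mathbb C^\times$. By (F3), the entries of $T_V(z)$ are exactly the products
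$$T_{V_1}(c_1z)_{i_1j_1}\cdots T_{V_n}(c_nz)_{i_nj_n}.$$
So (4) computes all of these at once, with no restriction on the indices or on the $c_k$.

### 2.4. The eigenvector theorem

Let $u$ be a character of the weight lattice, acting diagonally on $V$. Put $u_i=u(\alpha_i)$, and define the transfer matrix $\mathsf t_V(z)=\operatorname{tr}_V(u\,T_V(z))$.

**Theorem C.** *In the finite-dimensional case, let $\bar t$ be a coloured tuple of complex numbers with $p(\bar t)\ne0$. For any two of its members $s,t$, of colours $i,j$, assume that $s\neq t$ if $i=j$, and that $s\ne q^{b_{ij}}t$ if $b_{ij}\ne0$. Suppose that each $t\in\bar t$, of colour $i$, satisfies the Bethe equation*
$$\rho_t:=u_i\,\psi_i(t)\prod_{s\in\bar t\setminus\{t\}}\frac{\zeta(s,t)}{\zeta(t,s)}=1.\tag{5}$$
*Then, for every finite-dimensional $V$,*
$$\mathsf t_V(z)\,\widehat B(\bar t)=\operatorname{tr}_V\big(u\,\varphi_V(\bar t/z)\,\Lambda_V(z)\big)\,\widehat B(\bar t).$$

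The eigenvalue depends on $V$ only through its $q$-character.

## 3. The factor $\mathcal R^+$ and the proof of Theorem A

By (F3), the formula
$$\Delta'(x)=(\mathcal R^+)^{-1}\Delta^{\rm op}(x)\,\mathcal R^+=(\mathcal K\mathcal R^-)\,\Delta(x)\,(\mathcal K\mathcal R^-)^{-1}\tag{6}$$
defines an algebra homomorphism into the completed tensor square. From (1) and the formula for $\mathcal K$,
$$\mathcal K(e_i(t)\otimes1)\mathcal K^{-1}=e_i(t)\otimes\varphi_i^-(t),\qquad \mathcal K(1\otimes F_i(t))\mathcal K^{-1}=\varphi_i^+(t)\otimes F_i(t).\tag{7}$$

**Lemma 1.** *We have $\Delta'H_{i,r}=H_{i,r}\otimes1+1\otimes H_{i,r}$, and*
$$\Delta'e_{i,m}=1\otimes e_{i,m}+\sum_{r\ge0}e_{i,m+r}\otimes\varphi^-_{i,-r},\qquad \Delta'F_{i,0}=F_{i,0}\otimes1+\sum_{r\ge0}\varphi^+_{i,r}\otimes F_{i,r}.$$

*Proof.* Grade tensors by the height of the weight of the first factor. By (6), the lowest component of $\Delta'(x)$ is that of $\Delta^{\rm op}(x)$. Its highest component is the $\mathcal K$-conjugate of the highest component of $\Delta(x)$.

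For $H_{i,r}$, (F2) shows that both have height $0$. This gives the first formula.

For $F_{i,0}$, they have heights $-1$ and $0$, and they equal $F_{i,0}\otimes1$ and $\mathcal K(1\otimes F_{i,0})\mathcal K^{-1}$.

For $e_{i,m}$, take repeated commutators of $\Delta e_{i,0}$ with $\Delta H_{i,\pm1}$. This shows that $\Delta e_{i,m}$ is $e_{i,m}\otimes1$ plus terms of height at most $0$. Hence $\Delta^{\rm op}e_{i,m}$ is $1\otimes e_{i,m}$ plus terms of height at least $1$. Therefore $\Delta'e_{i,m}=1\otimes e_{i,m}+\mathcal K(e_{i,m}\otimes1)\mathcal K^{-1}$.

Now apply (7). ∎

Exponentiating the first relation in (1) gives, for $s$ of colour $i$,
$$\big(\varphi_i^\pm(s)E\,\varphi_i^\pm(s)^{-1}\big)(\bar t)=\frac{\zeta(s,\bar t)}{\zeta(\bar t,s)}E(\bar t).\tag{8}$$
The ratio is expanded at $s=\infty$ for the sign $+$, and at $s=0$ for the sign $-$.

**Lemma 2.** *There are linear operators $\partial^\pm_{i,r}$ on $U^+$ such that, with $\partial_i^\pm(s)=\sum_r\partial^\pm_{i,r}s^r$,*
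$$[F_i(s),E]=(\partial_i^+(s)E)\,\varphi_i^+(s)-(\partial_i^-(s)E)\,\varphi_i^-(s).\tag{9}$$
*The series $(\partial^\pm_i(s)E)(\bar t)$ are the expansions of $E(\bar t,s)/\zeta(\bar t,s)$ at $s=\infty$ and $s=0$ respectively. Moreover, $F_{i,r}\mapsto\partial^+_{i,r}$ defines an action $\triangleright$ of $U^-$ on $U^+$.*

*Proof.* For a monomial $E=e_1\cdots e_n$, with $e_a=e_{i_a,m_a}$, relation (1) gives (9) with
$$\partial_i^\pm(s)E=\sum_{a:\,i_a=i}s^{m_a}\,e_1\cdots e_{a-1}\;\varphi_i^\pm(s)\,e_{a+1}\cdots e_n\,\varphi_i^\pm(s)^{-1}.$$
By (F1), the elements $\varphi^+_{i,r},\varphi^-_{i,-r}$ with $r\geq0$ are linearly independent over $U^+$. Hence (9) determines the operators, independently of how $E$ is written. The description of their images under $\sigma$ follows from (2) and (8).

For the last claim, induce to $U$ the $U^0U^-$-module $\mathbb C[k_i^{\pm1}]$ on which all $H_{i,r}$ and $f_{i,m}$ act by zero. The induced module is $U^+\otimes\mathbb C[k_i^{\pm1}]$. By (9), $F_{i,r}$ acts on it as $\partial^+_{i,r}\otimes k_i-\partial^-_{i,r}\otimes k_i^{-1}$.

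Take a relation of weight $-\sum n_i\alpha_i$ among the $F_{i,r}$, and extract the coefficient of $\prod k_i^{n_i}$ in its action. The result is the same relation among the $\partial^+_{i,r}$. ∎

**Lemma 3.** *For $r\ge0$, we have $(\partial^+_{i,r}\otimes1)\mathcal R^+=\mathcal R^+(1\otimes F_{i,r})$.*

*Proof.* By Lemma 1, the identity $\Delta^{\rm op}(F_{i,0})\mathcal R^+=\mathcal R^+\Delta'(F_{i,0})$ reads
$$[F_{i,0}\otimes1,\mathcal R^+]=\mathcal R^+\sum_{r\ge0}\varphi^+_{i,r}\otimes F_{i,r}-(k_i^{-1}\otimes F_{i,0})\mathcal R^+ .$$
Expand the left side by (9), and compare coefficients of $\varphi^+_{i,r}$ in the first factor. ∎

**Proof of Theorem A(i).** Write $\mathcal R^+=\sum E_a\otimes y_a$, and put $\Pi(y)=\sum_a\varepsilon(y\triangleright E_a)\,y_a$ for $y\in U^-$. This map has three properties:

* $\Pi(1)=1$.
* $\Pi$ kills elements of positive degree, since every $E_a$ has degree at least $0$.
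* $\Pi(yy')=\Pi(y)y'$ for $y'\in U^-_{\le0}$, by Lemma 3.

These properties force $\Pi=P$. Iterating the formula for $\partial_i^+(s)$ in Lemma 2 gives (i). ∎

**Proof of Theorem A(ii).** The operator $\operatorname{ad}H_{i,1}$ multiplies $f_i(t)$ by $-C_{ii}(1)t$. Take its minimal polynomial on the endomorphisms of the module, rescale, and remove any power of $t$. This gives a polynomial $p_i$ that works for all $w$ at once.

Now let $p_i$ be any polynomials as in the statement, and put $G(\bar t)=D(\bar t)p(\bar t)\mathcal P(\bar t)w$. This is a power series. Let $s$ have colour $i$. By Lemmas 2 and 3, the series
$$\frac{\mathcal P(\bar t,s)}{\zeta(\bar t,s)}-\mathcal P(\bar t)F_i(s)\tag{10}$$
contains only negative powers of $s$, when each homogeneous component is expanded at $s=\infty$.

Apply (10) to $w$ and multiply by $p_i(s)$. The second term vanishes. So the powers of $s$ in $p_i(s)\mathcal P(\bar t,s)w/\zeta(\bar t,s)$ are bounded above.

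Multiply further by $D(\bar t)p(\bar t)$ and by the numerators of the nonconstant factors $\zeta(t,s)$. It follows that
$$G(\bar t,s)\prod_{t\in\bar t\text{ of colour }i}(t-s)$$
has bounded degree in $s$.

Any variable can play the role of $s$. Hence the product of $G$ with the Vandermonde polynomial in all its variables is a polynomial. The Vandermonde polynomial is homogeneous, so $G$ has only finitely many nonzero homogeneous components. ∎

We also need the injectivity of $\sigma$, proved in [NT] over $\mathbb Q(q)$. For our $q$ it follows from the above.

**Lemma 4.** *The map $\sigma$ is injective.*

*Proof.* By (F1), the spaces $(U^+_{\ge0})_{\beta,d}$ and $(U^-_{\le0})_{-\beta,-d}$ have the same finite dimension. Since $\Pi$ is the identity on $U^-_{\le0}$, the map $y\mapsto\varepsilon(y\triangleright\,\cdot\,)$ from the second space to the dual of the first is injective. It is therefore surjective.

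By Lemma 2, these functionals factor through $\sigma$. Thus $\sigma$ is injective on $U^+_{\ge0}$.

The automorphism $e_{i,m}\mapsto e_{i,m+1}$ multiplies $E(\bar t)$ by $\prod_{t\in\bar t}t$. A power of it moves any given $E$ into $U^+_{\ge0}$. ∎

## 4. Evaluation in the auxiliary module

**Proof of Proposition 1.** Only finitely many weights $\gamma$ have $\pi_V(U^+_\gamma)\ne0$. Fix one, and let $\bar x$ have weight $\gamma$. Let $\mathcal A$ be the Noetherian ring of Laurent polynomials in $\bar x$ that are symmetric in each colour. By Lemma 4, the map $E\mapsto D(\bar x)E(\bar x)$ identifies $U^+_\gamma$ with a subspace $J\subset\mathcal A$. Let $J'\subset J$ correspond to the kernel of $\pi_V$.

Since $C(r)$ is invertible, for each colour $j$ some linear combination of the $\operatorname{ad}H_{i,r}$ acts on $J$ as multiplication by the power sum $\sum_{x\text{ of colour }j}x^r$. These power sums, for $r\ne0$, generate $\mathcal A$. Hence $J$ and $J'$ are ideals.

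The module $J/J'$ is finite-dimensional, so its annihilator $\mathfrak a$ has finite codimension in $\mathcal A$. By the Artin–Rees lemma, for large $n$,
$$J\cap\mathfrak a^n\subset\mathfrak aJ\subset J'.$$
Therefore $\pi_V:J\to(\operatorname{End}V)_\gamma$ extends to a linear map on $\mathcal A$ that kills $\mathfrak a^n$.

Compose this extension with averaging over permutations within each colour. We obtain a linear map on $\mathbb C[\bar x^{\pm1}]$ that kills the ideal generated by $\mathfrak a^n$. That ideal has finite codimension. So the map depends only on finite jets at its finitely many zeros $\bar a$, which is the required form.

For each such $\bar a$, the module $J/J'\cong\pi_V(U^+_\gamma)$ contains a nonzero element on which $\mathcal A$ acts by evaluation at $\bar a$. By (8), it is a joint eigenvector for conjugation by the $\varphi_i^-(s)$, with eigenvalues $\zeta(s,\bar a)/\zeta(\bar a,s)$. Every such joint eigenvalue on $\operatorname{End}V$ is a ratio of $\ell$-weights of $V$. ∎

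**Lemma 5.** *For $E\in U^+$, with the right side expanded in powers of $\bar t$,*
$$\big((\sigma\otimes\pi_{V(z)})\Delta'E\big)(\bar t)=\Big\langle\frac{E(\bar t,z\bar x)}{\zeta(z\bar x,\bar t)}\Big\rangle_V\,\varphi_V(\bar t/z).$$

*Proof.* Take $E=e_{i_1,m_1}\cdots e_{i_n,m_n}$ and expand $\Delta'E$ by Lemma 1. After applying $\sigma\otimes1$, each term is specified by a subset $S$ of the positions and a colour-preserving bijection $a\mapsto t_a$ from $S$ to $\bar t$. The term is
$$\prod_{a\in S}t_a^{m_a}\prod_{a<b\text{ in }S}\zeta(t_a,t_b)$$
times the word obtained from $E$ by replacing each letter $a\in S$ with $\varphi^-_{i_a}(t_a)$.

Move the factors $\varphi^-$ to the right using (8). Apply $\sigma$, in variables $\bar x$, to what remains. A pair $(t,x)$ then contributes $\zeta(t,x)/\zeta(x,t)$ if the position of $t$ precedes that of $x$, and $1$ otherwise. By (2), the sum of all terms is $E(\bar t,\bar x)/\zeta(\bar x,\bar t)$, followed by $\varphi^-(\bar t)$.

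By homogeneity, $\pi_{V(z)}(E')=\langle E'(z\bar x)\rangle_V$ for all $E'\in U^+$. Multiply by $D(\bar t)$ and apply this to each coefficient in $\bar t$. Expansion in $\bar t$ commutes with differentiation in $\bar x$ and with evaluation at $\bar x=\bar a$, since the entries of $\bar a$ are nonzero. ∎

## 5. Proof of Theorem B

By (F3), $(\Delta^{\rm op}\otimes1)\mathcal R=\mathcal R_{23}\mathcal R_{13}$. So (6) gives
$$\mathcal R_{23}\,\mathcal R_{13}\,\mathcal R^+_{12}=\mathcal R^+_{12}\,(\Delta'\otimes1)(\mathcal R).\tag{11}$$
Once the affine degrees of the first and third factors are fixed, both sides are finite sums.

Let $M$ be the $U$-module induced from the trivial $U^0U^-$-module, with generator $\Omega$. By (F1), the map $E\mapsto E\Omega$ identifies $U^+$ with $M$. We may therefore apply $\sigma$ to elements of $M$, and the action of $U^+$ becomes left shuffle multiplication.

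Apply (11) to $\Omega\otimes v\otimes|0\rangle\in M\otimes V(z)\otimes W$, and then apply $\sigma$ to the first factor.

*Left side.* The operator $\mathcal R^+_{12}$ produces the family $X(\bar t)v\otimes|0\rangle$. The three factors of $\mathcal R_{13}=\mathcal R^+_{13}\mathcal K_{13}\mathcal R^-_{13}$ then act as follows.

* $\mathcal R^-_{13}$ acts as the identity, because $|0\rangle$ is a vacuum.
* $\mathcal K_{13}$ multiplies the family by $\psi(\bar t)$. This follows from (7) and $\mathcal K(\Omega\otimes|0\rangle)=\Omega\otimes|0\rangle$.
* $\mathcal R^+_{13}$ acts by left shuffle multiplication with $\mathcal P$, and $\mathcal P|0\rangle=B$.

Finally $\mathcal R_{23}$ acts as $T_V(z)$. The left side is therefore $\big((T_V(z)B)*(\psi X)\big)v$, where $(\psi X)(\bar t)=\psi(\bar t)X(\bar t)$.

*Right side.* Again $(\Delta'\otimes1)(\mathcal R^-)$ acts as the identity. By Lemma 1, $(\Delta'\otimes1)(\mathcal K)=\mathcal K_{13}\mathcal K_{23}$, which replaces $v$ by $\Lambda_V(z)v$. By Lemma 5 and (3), the operator $(\Delta'\otimes1)(\mathcal R^+)$ then produces $N(\bar t)v$. Finally $\mathcal R^+_{12}$ gives $(X*N)v$.

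We have proved
$$(T_V(z)B)*(\psi X)=X*N .$$
Since $(\psi X)*(\psi Y)=\psi\cdot(X*Y)=\mathbf 1$, it follows that
$$T_V(z)B=X*N*(\psi Y).$$
This is (4).

It remains to treat the finite-dimensional case. Let $\mathcal O$ be the ring obtained from $\mathbb C((z))[\bar t]$ by inverting $p(\bar t)$ and all $t-cz$, for $t\in\bar t$ and $c\in\mathbb C^\times$. It embeds in $\mathbb C((z))[[\bar t]]$. Its elements can be evaluated at every complex tuple with $p(\bar t)\ne0$. We claim that
$$\psi(\bar t),\quad\varphi_V(\bar t/z),\quad DB,\quad DX,\quad DY,\quad DN\qquad\text{have entries in }\mathcal O.\tag{12}$$

Apply $e_{i,0}$ to $p_i(t)f_i(t)|0\rangle=0$. This gives $p_i(t)\psi_i(t)|0\rangle=p_i(t)\varphi_i^+(t)|0\rangle$, so $p_i\psi_i$ is a polynomial. The same argument with a commutator shows that $\pi_V(\varphi_i^-(t))$ is rational and regular at $0$.

The claims for $DB$ and $DX$ follow from Theorem A(ii). The claim for $DY$ follows from the definition of $Y$, since poles between variables of equal colour cancel in shuffle products.

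For $DN$, Theorem A(ii) shows that $D(\bar t)D(\bar x)B(\bar t,z\bar x)/\zeta(z\bar x,\bar t)$ is a polynomial divided by a product of the following factors: a power of $z$, the product $p(\bar t)p(z\bar x)$, and factors $t-q^{b_{ij}}zx$. Its derivatives at $\bar x=\bar a$ therefore lie in $\mathcal O$.

This proves (12), so (4) is an identity of rational functions. ∎

## 6. Proof of Theorem C

First keep $\bar t$ variable. The matrix $Y(\bar t_3)$ lowers weights by $\operatorname{wt}\bar t_3$, so $Y(\bar t_3)\,u=u(\operatorname{wt}\bar t_3)\,u\,Y(\bar t_3)$. Cyclicity of the trace gives
$$\operatorname{tr}_V\big(uX(\bar t_1)N(\bar t_2)Y(\bar t_3)\big)=u(\operatorname{wt}\bar t_3)\operatorname{tr}_V\big(uY(\bar t_3)X(\bar t_1)N(\bar t_2)\big).$$
In the product of the functions $\rho_t$ of (5) over $t\in\bar t_3$, the factors with both variables in $\bar t_3$ cancel:
$$\prod_{t\in\bar t_3}\rho_t=u(\operatorname{wt}\bar t_3)\,\psi(\bar t_3)\,\frac{\zeta(\bar t_1,\bar t_3)\zeta(\bar t_2,\bar t_3)}{\zeta(\bar t_3,\bar t_1)\zeta(\bar t_3,\bar t_2)}.$$
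So Theorem B gives the off-shell identity
$$\mathsf t_V(z)\widehat B(\bar t)=\sum_{\bar t=\bar t_1\sqcup\bar t_2\sqcup\bar t_3}\Big(\prod_{t\in\bar t_3}\rho_t\Big)\,Z(\bar t_1,\bar t_2,\bar t_3),\tag{13}$$
where
$$Z=D(\bar t)\,\zeta(\bar t_3,\bar t_1)\zeta(\bar t_3,\bar t_2)\zeta(\bar t_1,\bar t_2)\operatorname{tr}_V\big(uY(\bar t_3)X(\bar t_1)N(\bar t_2)\big).$$

Each $Z$ is regular at the tuple in the theorem. Indeed, $D(\bar t)$ contains the factor $D(\bar t_1)D(\bar t_2)D(\bar t_3)$ needed for (12). Its remaining factors cancel the poles of the displayed $\zeta$'s between different colours. Poles between equal colours are excluded by hypothesis.

Each $\rho_t$ is also regular there. For $b_{ij}\neq0$ we have $\zeta(s,t)/\zeta(t,s)=(q^{b_{ij}}s-t)/(s-q^{b_{ij}}t)$, and otherwise the ratio is $1$.

By the Bethe equations, the value of (13) at this tuple is the value of $\sum Z$. As a rational function,
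$$\sum Z=D(\bar t)\operatorname{tr}_V\big(u\,(Y*X*N)(\bar t)\big)=D(\bar t)\operatorname{tr}_V\big(uN(\bar t)\big).$$
In (3), every nonempty tuple $\bar a$ contributes a matrix of nonzero weight, whose trace against $u$ vanishes. The empty tuple contributes $\varphi_V(\bar t/z)\Lambda_V(z)\,B(\bar t)$. This proves the theorem. ∎

## 7. Computing the coefficients

### 7.1. A finite recursion for $X$

Let $h$ be the linear combination of the $H_{i,1}$ with $[h,e_{j,m}]=e_{j,m+1}$ for all $j$. Put $\Theta=\Delta^{\rm op}(h)-h\otimes1-1\otimes h$. By Lemma 1,
$$\Theta\,\mathcal R^+=-[h\otimes1+1\otimes h,\ \mathcal R^+].$$
So the finite tensor $\Theta$ lies in $U^+\otimes U^-$. With $\theta=(\sigma\otimes\pi_{V(z)})\Theta$, we obtain
$$X(\bar t)=-\Big(\sum_{t\in\bar t}t+z\operatorname{ad}\pi_V(h)\Big)^{-1}(\theta*X)(\bar t)\qquad(\bar t\neq\varnothing).$$
Since $\theta(\varnothing)=0$, this determines $X$, and hence $Y$, from $X(\varnothing)=1$ in finitely many steps. A similar recursion for Yangians appears in [GTW].

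### 7.2. Residues for $\langle\cdot\rangle_V$

Let $V$ be simple, with lowest vector $v_-$, dual covector $v_-^*$, and $\varphi_i^\pm(s)v_-=\nu_i(s)v_-$. For $s$ of colour $i$, put
$$(\mathsf R_{i,r}G)(\bar x)=\sum_{s\ne0,\infty}\operatorname{Res}\ \nu_i(s)\frac{G(\bar x,s)}{\zeta(\bar x,s)}\frac{ds}{s^{r+1}} .$$
By (9) and the residue theorem, $F_{i,r}Ev_-=E'v_-$, where $\sigma E'=\mathsf R_{i,r}\,\sigma E$. Hence
$$v_-^*\big(F_{i_1,r_1}\cdots F_{i_l,r_l}\,E\,E''v_-\big)=\big(\mathsf R_{i_1,r_1}\cdots\mathsf R_{i_l,r_l}(\sigma E*\sigma E'')\big)(\varnothing).$$
As $V$ is simple, these expressions span all matrix elements of $\pi_V(E)$. The right side is a finite sum of derivatives of $D\cdot\sigma E$ at points. It therefore gives an explicit functional $\langle\cdot\rangle_V$ for use in (3). Compare the residue formulas in [Ne].

### 7.3. Type $A$ and the formulas of [BPRS]

Let $\mathfrak g=\mathfrak{sl}_n$ and $V=\mathbb C^n$, with $e_{k,m}\mapsto q^{km}\mathsf E_{k,k+1}$ and $f_{k,m}\mapsto q^{km}\mathsf E_{k+1,k}$. Write a variable of colour $k$ as $t=q^kw$, and let $\bar w^k$ be the set of these $w$, with $\bar w^0=\bar w^n=\varnothing$. Put
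$$\kappa=q-q^{-1},\qquad c=q^{1/2}+q^{-1/2},\qquad \mathsf f(x,y)=\frac{qx-q^{-1}y}{x-y}.$$
By (7), $\Lambda_V(z)=\operatorname{diag}(\lambda_j(z))$ with $\lambda_j(z)/\lambda_{j+1}(z)=\psi_j(q^jz)$.

For arguments of colours $k$ and $k+1$, we have $\zeta(q^{k+1},q^k)=0$ and $\zeta(q^k,q^{k+1})=c$. Checking on monomials with (2), we may take the $(i,j)$ entry of $\langle G\rangle_V$ to be $c^{\,i+1-j}G(q^i,\dots,q^{j-1})$ for $i<j$. No derivatives occur. Thus $N$ is upper triangular, with
$$N_{ij}(\bar t)=c^{\,i+1-j}\lambda_j(z)\,\mathsf f(z,\bar w^{j-1})\,\mathsf f(\bar w^j,z)\,\frac{B(\bar t,\bar z_{ij})}{\zeta(\bar z_{ij},\bar t)},\qquad\bar z_{ij}=(q^iz,\dots,q^{j-1}z).$$
For $i=j$ the tuple $\bar z_{ij}$ is empty and the power of $c$ is omitted.

For $i<j$, the entries $X_{ji}$ and $Y_{ji}$ depend on one variable of each colour $i,\dots,j-1$:
$$X_{ji}=-\frac{\kappa z}{z-w_i}\prod_{k=i}^{j-2}\frac{\kappa q^{1/2}w_k}{qw_{k+1}-w_k},\qquad Y_{ji}=\frac{\kappa z}{z-w_{j-1}}\prod_{k=i}^{j-2}\frac{\kappa q^{1/2}w_{k+1}}{qw_{k+1}-w_k}.$$

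To prove this, set $z=1$ and use induction on $l=j-i$. The case $l=1$ is Lemma 3. For $l\geq2$, the proposed $X_{ji}$ has the property stated for (10) in every variable:

* In $w_i$, partial fractions show that the nonnegative part of $X_{ji}/\zeta(t_{i+1},t_i)$ is $X_{j,i+1}X_{i+1,i}$.
* In each other variable, only negative powers occur.

So each homogeneous component $g/D$ of its difference from the true entry vanishes as any one variable tends to $\infty$. This forces $\deg g\le l-2<\deg D$. These components have degree at least $0$, so $g=0$. Finally, $(X*Y)_{ji}=0$ reduces to the telescoping identity
$$\frac{w_{j-1}}{1-w_{j-1}}-\frac{w_i}{1-w_i}=\sum_{k=i+1}^{j-1}\frac{w_k-w_{k-1}}{(1-w_k)(1-w_{k-1})}.$$

For $n=3$, normalize by $\mathbb B(\bar w^1;\bar w^2)=B(\bar t)/\big(\zeta(\bar t^{\,1},\bar t^{\,2})\psi_2(\bar t^{\,2})\big)$, where $\bar t^{\,k}=q^k\bar w^k$. The $(1,3)$ and $(1,2)$ entries of (4), for example, become
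$$T_{13}(z)\,\mathbb B(\bar w^1;\bar w^2)=\lambda_2(z)\,\mathbb B(\bar w^1,z;\bar w^2,z),$$
$$T_{12}(z)\,\mathbb B(\bar w^1;\bar w^2)=\lambda_2(z)\Big[\mathsf f(\bar w^2,z)\,\mathbb B(\bar w^1,z;\bar w^2)+\sum_{w\in\bar w^2}\frac{\kappa z}{z-w}\,\mathsf f(\bar w^2\setminus w,w)\,\mathbb B(\bar w^1,z;\bar w^2\setminus w,z)\Big].$$
These are the formulas of [BPRS], after inverting $q$ and the spectral parameters to account for the opposite mode convention.
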